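\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ch}{\operatorname{char}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
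\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\title[Log-concavity of characters of simple modules]{Log-concavity of
characters of simple highest weight modules,\\ and of all simple weight
modules in type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Huh--Matherne--M\'esz\'aros--St.~Dizier conjectured that the normalized
shifted characters of every simple $\mathfrak{sl}_n(\CC)$-module with
integral highest weight are Lorentzian, so that its weight multiplicities
are log-concave along root directions. Khare--Matherne--St.~Dizier proved
the corresponding statement for parabolic Verma modules, and extended the
conjecture to arbitrary highest weights and to direct sums of special linear
Lie algebras.

We prove both conjectures in full. We then remove the highest weight
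hypothesis: the conclusion holds for every simple weight module with
finite-dimensional weight spaces. The main tool is a Hodge index theorem for
the projective scheme attached to a multigraded module over an almost
commutative algebra. In this theorem the simplicity of the module replaces
the irreducibility of the scheme.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

This paper concerns the log-concavity of weight multiplicities in
representations of the special linear Lie algebra. Its starting point is the
fact that, after a shift and a normalization, the characters of the following
modules are Lorentzian polynomials:
\begin{enumerate}
\item finite-dimensional simple modules and Verma modules, by
Huh--Matherne--M\'esz\'aros--St.~Dizier \cite[Theorem~3 and
Proposition~13]{HMMS};
\item all parabolic Verma modules, by Khare--Matherne--St.~Dizier
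\cite[Theorem~1.5]{KMS}.
\end{enumerate}

The same property was conjectured for all simple modules with integral
highest weight in \cite[Conjecture~12]{HMMS}, and for arbitrary highest
weights over direct sums of special linear algebras in
\cite[Conjecture~1.9]{KMS}. Result~(2) settles the cases in which the simple
module happens to be a parabolic Verma module \cite[Appendix~A]{KMS}.
Leake and Mohammadi Yekta \cite{LY} have since used~(2) to bound weight
multiplicities. Several other conjectures of \cite{HMMS}, on skew Schur,
Schubert, key and Grothendieck polynomials, were recently proved in
\cite{ND,NW,Zhang}. To our knowledge the conjecture on simple modules has
remained open, as has its weaker discrete form \cite[Conjecture~10]{HMMS}.
Our goal is to prove it. We first fix notation.

\begin{definition}
Let $\NN=\{0,1,\dots\}$ and $[n]=\{1,\dots,n\}$, and let
$\eps_1,\eps_2,\dots$ denote standard basis vectors. For $r\in\NN^n$ put
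$x^r=\prod_i x_i^{r_i}$, $r!=\prod_i r_i!$ and $|r|=\sum_i r_i$.

We work with $\fg=\mathfrak{gl}_n(\CC)$, or with a block diagonal subalgebra
$\fg=\bigoplus_{t=1}^T\mathfrak{gl}_{n_t}(\CC)$ of it, so that weights are
vectors in $\CC^n$. Modules over $\bigoplus_t\mathfrak{sl}_{n_t}(\CC)$ are
included by letting the center act by zero. A \emph{weight module} is a
$\fg$-module $V=\bigoplus_\mu V_\mu$ with finite-dimensional weight spaces on
which the center of $\fg$ acts by scalars. Its \emph{normalized shifted
characters} are
\begin{equation}\label{Enormal}
P_{V,\mu}(x)=N(x^{-\mu}\cdot\ch V):=\sum_{r\in\NN^n}\dim V_{\mu+r}\,
\frac{x^r}{r!},\qquad \mu\in\CC^n.
\end{equation}
\end{definition}

These are homogeneous polynomials, because all weights of $V$ have the same
coordinate sum. If $V(\lambda)$ is the simple module of highest weight
$\lambda$, then the polynomials in the two conjectures are
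$P_{V(\lambda),\lambda-\delta}$ for $\delta\in\NN^n$.

\subsection{Lorentzian polynomials}

\begin{definition}[\cite{BH}]
A homogeneous polynomial of degree $d$ with nonnegative coefficients is
\emph{Lorentzian} if its support is M-convex\footnote{That is, if $r,r'$ are
in the support and $r_i>r_i'$, then $r-\eps_i+\eps_j$ is in the support for
some $j$ with $r_j<r'_j$. This holds when all monomials of degree $d$ occur.}
and each of its partial derivatives of order $d-2$ is a quadratic form with
at most one positive eigenvalue. The zero polynomial is Lorentzian.
\end{definition}

We use the following results of Br\"and\'en and Huh.

\begin{theorem}[{\cite[Section~2]{BH}}]\label{TBH}
The class of Lorentzian polynomials is closed under limits in a fixed degree,
partial derivatives, setting variables to zero, and products. A nonzero
Lorentzian polynomial is log-concave on the positive orthant.
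\end{theorem}

\subsection{Main results}

\begin{theorem}\label{T1}
Let $V=V(\lambda)$ be the simple $\mathfrak{gl}_n(\CC)$-module with an
arbitrary highest weight $\lambda\in\CC^n$. Then $P_{V,\mu}$ is Lorentzian
for every $\mu\in\CC^n$. In particular,
\begin{enumerate}
\item $P_{V,\mu}$ is zero or log-concave on $\mathbb{R}_{>0}^n$, and
\item for all $\mu\in\CC^n$ and $i,j\in[n]$,
\begin{equation}\label{Edisc}
(\dim V_\mu)^2\geq \dim V_{\mu+\eps_i-\eps_j}\cdot\dim V_{\mu-\eps_i+\eps_j}.
\end{equation}
\end{enumerate}
\end{theorem}

For integral $\lambda$ this proves \cite[Conjectures~10 and~12]{HMMS}. Since
non-integral weights are allowed, Theorem~\ref{T1} also contains
\cite[Theorem~1.5]{KMS}, which is the case $\dim L<\infty$ of the next
statement.

\begin{corollary}\label{Cind}
If a $\mathfrak{gl}_n(\CC)$-module $V$ is induced from a simple highest
weight module $L$ over the Levi factor of a standard parabolic subalgebra,
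then every $P_{V,\mu}$ is Lorentzian.
\end{corollary}

Our second result contains \cite[Conjecture~1.9]{KMS}, and shows that a
highest weight vector is not needed.

\begin{theorem}\label{T2}
The conclusions of Theorem~\ref{T1} hold for every simple weight module $V$
over $\bigoplus_{t=1}^T\mathfrak{gl}_{n_t}(\CC)$.
\end{theorem}

Neither simplicity nor type $A$ can be omitted. Log-concavity fails for
certain non-simple highest weight modules over $\mathfrak{sl}_4(\CC)$
\cite[Section~5]{KMS}, and for a finite-dimensional simple module over
$\mathfrak{sp}_4(\CC)$ \cite[Section~3.1]{HMMS}.

The usual geometric way to prove that a polynomial is Lorentzian is to
realize it as a volume polynomial of an \emph{irreducible} variety. However,
Williamson \cite{Will} showed that the variety associated to a simple highest
weight module can be reducible, even in type $A$. Our third result, from
which the others follow, avoids irreducibility.

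\begin{definition}\label{Dpair}
Let $\sA$ be a $\ZZ^m$-graded $\CC$-algebra with an exhaustive algebra
filtration $F_0\sA\subseteq F_1\sA\subseteq\cdots$ by graded subspaces, such
that $\sB=\gr\sA$ is commutative and finitely generated. Let $\sM=\sA v$ be a
graded module generated by $v\in\sM_0$, filtered by $F_i\sM=F_i\sA\cdot v$.
Thus $\gr\sM$ is a $\ZZ^m$-graded quotient ring of $\sB$. Put
$S=\bigoplus_{a\in\NN^m}(\gr\sM)_a$. We call $(\sA,\sM)$ a \emph{simple pair}
if
\begin{enumerate}
\item[(S1)] $S_0=\CC$, and the algebra $S$ is generated by finitely many
elements with degrees in $\{\eps_1,\dots,\eps_m\}$;
\item[(S2)] for each $a\in\NN^m$, the $\sA_0$-module $\sM_a$ is simple or
zero.
\end{enumerate}
\end{definition}

By (S1), $S$ is a multihomogeneous coordinate ring of a closed subscheme $X$
of a product of $m$ projective spaces. It carries line bundles $\cO_X(a)$ for
$a\in\ZZ^m$, and $\dim\sM_a=\chi(\cO_X(a))$ when all $a_i$ are large. Put
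$D_i=c_1(\cO_X(\eps_i))$. We write $\int_X$ for the degree on the
top-dimensional part of the fundamental cycle, counted with multiplicities.

\begin{theorem}\label{T3}
Let $X$ be the scheme of a simple pair, of dimension $d\geq0$, and let $\cE$
be a globally generated vector bundle on $X$. Then for $0\leq j\leq d$ the
polynomial
\[
\int_X c_j(\cE)\,(x_1D_1+\cdots+x_mD_m)^{d-j}
\]
is Lorentzian.
\end{theorem}

The proof of Theorem~\ref{T3} is modeled on the Riemann--Roch proof of the
Hodge index theorem \cite[Theorem~V.1.9]{Har}. If $X$ is an integral surface
and $D$ has degree zero, then $\chi(\cO_X(tD))$ is bounded above, so
$D^2\leq0$. On a reducible surface this fails, since $D$ may have positive
degree on one component. We show that (S2) allows one to redistribute the
degree among the components without changing any Euler characteristic. For
this we adapt the elementary modifications of Langton \cite{Langton}. Simpson
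\cite{Simpson} used such modifications to produce filtrations of connections
whose associated graded objects are semistable; see also \cite{Langer}.

We do not know whether the polynomials in Theorem~\ref{T1} are always volume
polynomials of irreducible varieties.

\subsection*{Organization}
Section~\ref{Sback} recalls the facts we need on highest weight modules and
flow polytopes. Section~\ref{Shodge} proves Theorem~\ref{T3}, and uses no Lie
theory. In Section~\ref{Smain} we express the weight multiplicities of
$V(\lambda)$ as intersection numbers for a simple pair, and deduce
Theorem~\ref{T1} and Corollary~\ref{Cind}. Section~\ref{Sfinal} proves
Theorem~\ref{T2}.

\section{Background on highest weight modules and flow
polytopes}\label{Sback}

In this section and in Section~\ref{Smain}, $\fg=\mathfrak{gl}_n(\CC)$, with
the Borel subalgebra of upper triangular matrices. Our general reference is
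\cite{Hum}.

\subsection{Verma modules and translation functors}
Put $\rho=(n-1,\dots,1,0)$. We write $M[\ell]$ and $V[\ell]$ for the Verma
module and the simple module of highest weight $\ell-\rho$. Thus
$\dim M[\ell]_\mu=K(\ell-\rho-\mu)$, where the Kostant partition function
$K(a)$ counts the ways to write $a$ as a sum of roots $\eps_i-\eps_j$ with
$i<j$. The modules $M[\ell]$ and $M[\ell']$ have the same central character
if and only if $\ell'$ is a permutation of $\ell$. The character of $V[\ell]$
is an integer combination of the $\ch M[u\ell]$, where $u$ runs over
\[
W_\ell:=\{u\in\mathfrak{S}_n:u\ell-\ell\in\ZZ^n\}.
\]
We need no information on the coefficients beyond Jantzen's translation
principle, in the following form.

\begin{theorem}[{\cite[2.10--2.11]{Jantzen}; see also
\cite[Chapter~7]{Hum}}]\label{Ttrans}
Let $\ell\in\CC^n$ have distinct entries, and let $\ell'\in\ell+\ZZ^n$.
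Suppose that for all $i<j$ with $\ell_i-\ell_j\in\ZZ$,
\[
\ell_i-\ell_j>0\quad\Longleftrightarrow\quad\ell'_i-\ell'_j>0.
\]
Let $\mathcal{T}$ be the exact functor that tensors with the
finite-dimensional simple module of extremal weight $\ell'-\ell$, and then
projects to the generalized central character of $M[\ell']$. Then
$\mathcal{T}V[\ell]\cong V[\ell']$, and $\mathcal{T}M[u\ell]\cong M[u\ell']$
for all $u\in W_\ell$.
\end{theorem}

\subsection{The coordinate ring of the flag variety}\label{Sflag}
A \emph{partition} is a weakly decreasing vector $z\in\NN^n$, that is, an
$\NN$-combination of the vectors $\omega_k=\eps_1+\cdots+\eps_k$ for
$k\in[n]$. The variety of complete flags of quotients
$\CC^n=Q_n\twoheadrightarrow\cdots\twoheadrightarrow Q_1$ embeds in a product
of projective spaces via the rank one quotients
$\bigwedge^k\CC^n\twoheadrightarrow\bigwedge^kQ_k$. Its multihomogeneous
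coordinate ring is
\[
\cR=\bigoplus_{z\text{ a partition}}V(z),
\]
on which $\fg$ acts by derivations \cite[Sections~8.4 and~9.1]{FulY}. This
ring is generated by the Pl\"ucker coordinates
$y_I\in V(\omega_{|I|})=\bigwedge^{|I|}\CC^n$, for
$\emptyset\neq I\subseteq[n]$. The weight of $y_I$ is
$\eps_I=\sum_{i\in I}\eps_i$.

\subsection{The Lidskii formula}\label{Slid}
Fix an integer $q\geq1$. Let $G$ be the directed graph on $[n+1]$ with one
edge $i\to j$ for each $i<j\leq n$, and with $q$ edges from each $i\in[n]$ to
the sink $n+1$. For $a\in\ZZ^n$, let $K_G(a)$ be the number of nonnegative
integer flows on $G$ with net outflow $a_i$ at each $i\in[n]$. Put
$\mathbf{1}=(1,\dots,1)$ and $o=\rho+(q-1)\mathbf{1}$, so that $o_i+1$ is the
outdegree of $i$.

\begin{theorem}[{\cite[Theorem~38]{BV}; see also
\cite[Theorem~1.1]{MM}}]\label{Tlid}
For $a\in\NN^n$,
\[
K_G(a)=\sum_{r\in\NN^n,\ |r|=|o|}K(r-o)\prod_{i=1}^n\binom{a_i+o_i}{r_i}.
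\]
\end{theorem}

Thus $K_G$ agrees on $\NN^n$ with a polynomial of degree $|o|$, whose top
homogeneous part is
\begin{equation}\label{Evol}
\operatorname{vol}(a):=\sum_{r\in\NN^n}K(r-o)\,\frac{a^r}{r!}.
\end{equation}

\section{A Hodge index theorem for simple pairs}\label{Shodge}

In this section we prove Theorem~\ref{T3}. Fix a simple pair $(\sA,\sM)$ with
scheme $X$. We may assume $d=\dim X\geq2$: in smaller dimensions the theorem
only asserts the nonnegativity of intersection numbers of Chern classes of
globally generated bundles. For $a\in\mathbb{R}^m$ put $D_a=\sum_ia_iD_i$.

\subsection{Rank and degree}\label{Sdeg}
By Gordan's lemma, $\sB_0$ and $\bigoplus_{k\geq0}\sB_{(k,\dots,k)}$ are
finitely generated algebras. So we may choose a positive multiple $\theta$ of
$(1,\dots,1)$ such that $\bigoplus_{k\geq0}\sB_{k\theta}$ is generated by
$\sB_\theta$ over $\sB_0$. Put
\[
R=\bigoplus_{k\geq0}\sA_{k\theta},\qquad Y=\operatorname{Proj}(\gr R),
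\]
where the grading is by $k$. Then $Y$ is quasi-projective, it contains $X$ as
a closed subscheme, and the ample bundle $\cO_Y(1)$ restricts to
$\cO_X(\theta)$. Let $\cC$ be the category of coherent sheaves on $Y$ that
are set-theoretically supported on $X$. By d\'evissage, $K_0(\cC)$ is the
Grothendieck group of coherent sheaves on $X$. For $\cF\in\cC$, let $\rk\cF$
be the sum of the lengths of $\cF$ at the generic points of the
$d$-dimensional components of $X$.

Let $\pi:\bP\to X$ be the bundle of lines in a vector bundle of rank $s+1$,
and put $e=d+s$. Fix very ample line bundles $H_1,\dots,H_{e-1}$ on $\bP$.
For a coherent sheaf $\cF$ on $X$ define
\[
\chi_i(\cF)=\chi\Bigl(\bP,\ [\pi^*\cF]\cdot\prod_{k=1}^{e-i}
\bigl(1-[H_k^{-1}]\bigr)\Bigr)\quad(i=1,2),\qquad\deg\cF:=\chi_1(\cF).
\]
These are the Euler characteristics of $\pi^*\cF$ on a general complete
intersection curve and surface. They are additive, so they extend to
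$K_0(\cC)$. We omit $\pi^*$ from divisor classes. The following facts come
from the description of intersection numbers by Euler characteristics
\cite[Chapter~I]{Kleiman}.
\begin{enumerate}
\item[(D1)] If $\cF\in\cC$ has dimension less than $d$, then $\deg\cF\geq0$,
with equality if and only if $\dim\cF\leq d-2$.
\item[(D2)] The difference $\deg\cF(1)-\deg\cF$ is a linear function of the
$d$-cycle of $\cF$. Hence there is $c_0\in\NN$ with
$\deg\cF(b)\leq\deg\cF+bc_0\rk\cF$ for all $\cF\in\cC$ and $b\in\NN$.
\item[(D3)] For $a\in\ZZ^m$, and integers $t\to\infty$,
\begin{align*}
\deg\cO_X(a)&=\deg\cO_X+\int_\bP D_aH_1\cdots H_{e-1},\\
\chi_2(\cO_X(ta))&=\frac{t^2}{2}\int_\bP D_a^2H_1\cdots H_{e-2}+O(t).
\end{align*}
\end{enumerate}

\begin{definition}
A sheaf $\cF\in\cC$ is \emph{$c$-bounded} if every nonzero coherent subsheaf
$\cN\subseteq\cF$ has dimension $d$ and satisfies $\deg\cN\leq c\rk\cN$.
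\end{definition}

Subsheaves and finite direct sums of $c$-bounded sheaves are $c$-bounded.

\subsection{Elementary modifications}
The next result is the only place where (S2) is used. Compare its proof with
\cite[Theorem~2.B.1]{HL}.

\begin{proposition}\label{Plangton}
Let $a\in\ZZ^m$ and $c\in\ZZ$ satisfy $\deg\cO_X(a)<c\rk\cO_X$. Then some
$c$-bounded sheaf has the same class in $K_0(\cC)$ as $\cO_X(a)$.
\end{proposition}

\begin{proof}
Put $\varphi=\deg-c\rk$. We find a sheaf in the given class all of whose
nonzero subsheaves have $\varphi<0$. Such a sheaf is $c$-bounded, by (D1).

Note that $\varphi$ is bounded above on the subsheaves of any fixed
$\cF\in\cC$. Indeed, $\cF$ has a finite filtration whose quotients are line
bundles $\mathcal{L}$ on integral subschemes of $X$, and a nonzero subsheaf
of $\mathcal{L}$ has $\varphi\leq\varphi(\mathcal{L})$ by (D1).

\smallskip\noindent\textbf{Step 1: a sequence of lattices.}
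Let $\widetilde R=\bigoplus_i\hbar^iF_iR\subseteq R[\hbar]$ be the Rees
algebra, so that $\widetilde R/\hbar\widetilde R=\gr R$. Below, $k$ ranges
over the integers with $a+k\theta\in\NN^m$. Call
$\Lambda=\bigoplus_k\Lambda_k$ a \emph{lattice} if each $\Lambda_k$ is a full
$\CC[[\hbar]]$-lattice in the finite-dimensional space
$\sM_{a+k\theta}\otimes\CC((\hbar))$, if
$\widetilde R\Lambda\subseteq\Lambda$, and if $\Lambda/\hbar\Lambda$ is a
finitely generated $\gr R$-module whose sheaf lies in $\cC$. For example,
\[
\Lambda^0_k=\sum_i\hbar^i\,\CC[[\hbar]]\cdot F_i\sM_{a+k\theta}
\]
defines a lattice with $\Lambda^0/\hbar\Lambda^0=\bigoplus_kS_{a+k\theta}$,
whose sheaf is $\cO_X(a)$.

Suppose that a lattice $\Lambda^j$ has been constructed, and that the sheaf
$\cF_j$ of $\Lambda^j/\hbar\Lambda^j$ has the class of $\cO_X(a)$. Among the
subsheaves of $\cF_j$ on which $\varphi$ is largest, choose $\cN_j$ maximal
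under inclusion, and put $\cG_j=\cF_j/\cN_j$. Then
\begin{equation}\label{Eneg}
\varphi<0\text{ on every nonzero subsheaf of }\cG_j.
\end{equation}
Also $\cG_j\neq0$, since $\varphi(\cN_j)\geq0>\varphi(\cF_j)$. By (D1),
$\cG_j$ is pure of dimension $d$. Let $\Lambda^{j+1}$ be the kernel of
$\Lambda^j\to\bigoplus_kH^0(\cG_j(k))$. It contains $\hbar\Lambda^j$, and
there is an exact sequence of $\gr R$-modules
\[
0\to\Lambda^j/\Lambda^{j+1}\xrightarrow{\ \hbar\ }
\Lambda^{j+1}/\hbar\Lambda^{j+1}\to\Lambda^{j+1}/\hbar\Lambda^j\to0.
\]
The outer terms are a quotient and a submodule of
$\Lambda^j/\hbar\Lambda^j$. So $\Lambda^{j+1}$ is a lattice, and on sheaves
we get
\begin{equation}\label{Eswap}
0\to\cG_j\to\cF_{j+1}\to\cN_j\to0.
\end{equation}
In particular $[\cF_{j+1}]=[\cF_j]$. If some $\cN_j$ is zero, we are done
by~\eqref{Eneg}. Assume for contradiction that none is.

\smallskip\noindent\textbf{Step 2: the sheaves $\cG_j$ stabilize.}
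By~\eqref{Eswap} and the choice of $\cN_j$,
\[
0\leq\varphi(\cN_{j+1})\leq\varphi(\cN_{j+1}\cap\cG_j)+\varphi(\cN_j).
\]
So by~\eqref{Eneg} the integers $\varphi(\cN_j)$ are eventually constant, and
from then on $\cN_{j+1}\cap\cG_j=0$. The maps $\cG_j\to\cG_{j+1}$ are then
injective. The ranks of the $\cG_j$ are bounded, so they too are eventually
constant. The cokernels then have rank and degree zero, and hence dimension
at most $d-2$.

Embed $Y$ in a projective space as a locally closed subscheme. Since $X$ is
projective, the $\cG_j$ are coherent sheaves on that space, of some
codimension $p$. Put $\cG^D=\mathcal{E}xt^p(\cG,\omega)$, where $\omega$ is
the canonical bundle. The functors $\mathcal{E}xt^p(-,\omega)$ and
$\mathcal{E}xt^{p+1}(-,\omega)$ vanish on sheaves of codimension at least
$p+2$, and a pure sheaf $\cG$ embeds naturally in $\cG^{DD}$
\cite[Propositions~1.1.6 and~1.1.10]{HL}. Thus for large $j$ the maps
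$\cG_j^{DD}\to\cG_{j+1}^{DD}$ are isomorphisms, and the $\cG_j$ form an
increasing chain in one coherent sheaf. After discarding finitely many terms
and renumbering, all the maps $\cG_j\to\cG_{j+1}$ with $j\geq0$ are
isomorphisms.

\smallskip\noindent\textbf{Step 3: a contradiction to simplicity.}
Since $\cN_0$ and $\cG_0$ are nonzero, Serre's theorems give a $k$ for which
$\Lambda^0_k/\hbar\Lambda^0_k\to H^0(\cG_0(k))$ is surjective, with nonzero
kernel and nonzero image. Fix this $k$. The map
\[
\hbar:\Lambda^j_k/\Lambda^{j+1}_k\to\Lambda^{j+1}_k/\Lambda^{j+2}_k
\]
is a restriction of the isomorphism $H^0(\cG_j(k))\to H^0(\cG_{j+1}(k))$. By
induction, $\Lambda^j_k/\Lambda^{j+1}_k=H^0(\cG_j(k))\neq0$ for all $j$, and
these maps are bijective. Hence
$\Lambda^j_k=\hbar^j\Lambda^0_k+\Lambda^{j+1}_k$, and so
$\Lambda^1_k=\hbar\Lambda^0_k+\Lambda^j_k$ for all $j\geq1$. As
$\Lambda^1_k\neq\hbar\Lambda^0_k$, every $\Lambda^j_k$ contains a vector of
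$\Lambda^0_k\setminus\hbar\Lambda^0_k$.

By (S2) and Burnside's theorem, $\sA_0$ maps onto
$\End_\CC(\sM_{a+k\theta})$. Therefore the $\CC[[\hbar]]$-span of the image
of $\widetilde R_0$ contains $\hbar^b\End_{\CC[[\hbar]]}(\Lambda^0_k)$ for
some $b\in\NN$. Each $\Lambda^j_k$ is stable under this span, so it contains
$\hbar^b\Lambda^0_k$. But then
$\Lambda^b_k=\hbar^b\Lambda^0_k+\Lambda^{b+1}_k=\Lambda^{b+1}_k$, a
contradiction.
\end{proof}

\subsection{Restriction to a generic curve}
The next result is purely commutative. Its proof combines a weak form of the
Grauert--M\"ulich argument \cite[Section~3.1]{HL} with an argument of Mumford
\cite[Lecture~14]{Mum}. We give the details, since $X$ is arbitrary and the
$H_i$ may be distinct.

\begin{proposition}\label{Pbound}
For each $c\in\NN$, the function $\chi_2$ is bounded above on the $c$-bounded
sheaves $\cF\in\cC$ with $\rk\cF\leq c$ and $\deg\cF\geq-c$.
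\end{proposition}

\begin{proof}
\textbf{Step 1: reduction to an integral variety.}
Choose $b\in\NN$ such that $\mathcal{I}_Z(b)$ is globally generated on $Y$
for each $d$-dimensional component $Z$ of $X$, taken with its reduced
structure. Suppose $\cF\neq0$, and choose such a $Z$ in its support.
Finitely many generating sections of $\mathcal{I}_Z(b)$ define a map
$\cF\to\cF(b)^{\oplus l}$, whose kernel $\cF'$ consists of the sections
killed by $\mathcal{I}_Z$. Thus $\cF'$ is a nonzero torsion-free
$\cO_Z$-module, and $\cF/\cF'$ is $(c+bc_0)$-bounded by (D2).

Repeating this at most $c$ times, we filter $\cF$ with quotients that are
torsion-free sheaves on components of $X$, and are $c'$-bounded for
$c'=c+cbc_0$. Their degrees add up to $\deg\cF$, so each is at least
$-c-cc'$. After enlarging $c$, we may therefore assume that $\cF$ is
torsion-free of rank $r\leq c$ on a fixed integral component $Z$.

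\smallskip\noindent\textbf{Step 2: the generic curve and surface.}
Put $\bP_Z=\pi^{-1}(Z)$. Let $\Pi$ be the affine space
$\prod_{i=1}^{e-1}H^0(\bP_Z,H_i)$, with function field $\mathbb{K}$. For
$0\leq i\leq e-1$ let
\[
I_i=\{(p,t)\in\bP_Z\times\Pi:t_1(p)=\cdots=t_i(p)=0\}.
\]
This is a vector bundle over $\bP_Z$. So it is integral and smooth over $Z$,
and torsion-free sheaves on $Z$ pull back to torsion-free sheaves on it. As
the bundles $H_1,\dots,H_i$ are ample, $I_i\to\Pi$ is surjective. Its generic
fiber is an integral projective $\mathbb{K}$-scheme of dimension $e-i$, whose
local rings are local rings of $I_i$.

Let $\Sigma\supset C$ be the generic fibers for $i=e-2$ and $i=e-1$, and let
$\cF_\Sigma$ and $\cF_C$ be the pullbacks of $\cF$. Each $t_{i+1}$ is a
nonzerodivisor on the pullback of $\cF$ to the generic fiber of $I_i$.
Computing cohomology over $\mathbb{K}$, we obtain
\[
\chi(\cF_\Sigma)=\chi_2(\cF),\qquad\chi(\cF_C)=\deg\cF.
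\]
The same holds for subsheaves of $\cF$. For the rest of this proof, $(j)$
denotes the twist by $H^j$, where $H=H_{e-1}$.

\smallskip\noindent\textbf{Step 3: a uniform vanishing statement.}
We claim that $H^0(\cF_C(-j))=0$ for all $j\geq j_0$, where $j_0\in\NN$ does
not depend on $\cF$.

The function field $\Omega$ of $C$ is that of $I_{e-1}$. It is a purely
transcendental extension $\CC(Z)(u_1,\dots,u_l)$. The derivations
$\partial_i=\partial/\partial u_i$ are rational sections of the relative
tangent bundle of $I_{e-1}\to Z$. Choose an effective Cartier divisor
$\Delta$ on $C$, cut out by a section of a positive power of $H$, such that
$f\partial_i$ is regular at every point of $C$ for all $i$, where $f$ is a
local equation of $\Delta$. This choice does not involve $\cF$.

Let $\cF_\eta$ be the generic stalk of $\cF$. The $\partial_i$ act on
$\cF_\eta\otimes_{\CC(Z)}\Omega$ through the second factor, and $f\partial_i$
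preserves the stalks of $\cO_C$ and of $\cF_C$. By the Leibniz rule,
\[
\partial_i\,H^0(\cF_C\otimes\cO_C(k\Delta))\subseteq
H^0(\cF_C\otimes\cO_C((k+2)\Delta))\qquad(k\in\ZZ).
\]
Suppose $\sigma$ is a nonzero section of $\cF_C\otimes\cO_C(-k\Delta)$. The
$\Omega$-span of the derivatives of $\sigma$ of order at most $i$ grows
strictly with $i$ until it is stable under all the derivations. So the
derivatives of order at most $r$ span a stable subspace $U$, of some
dimension $r'\geq1$. It has a basis of global sections of
$\cF_C\otimes\cO_C((2r-k)\Delta)$.

Put a basis of $U$ in reduced row echelon form with respect to a basis of
$\cF_\eta$. The derivative of a row lies in $U$ and vanishes at all pivots,
so it is zero. Hence $U=U_0\otimes\Omega$ for a subspace
$U_0\subseteq\cF_\eta$. Let $\cN=\cF\cap U_0$. Since $(\cF/\cN)_C$ is
torsion-free, $\cN_C=\cF_C\cap U$. Our basis of sections thus gives an
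injection $\cO_C((k-2r)\Delta)^{\oplus r'}\to\cN_C$ whose cokernel has finite
length. Consequently
\[
r'\bigl(\chi(\cO_C)+(k-2r)\deg_C\Delta\bigr)\leq\chi(\cN_C)=\deg\cN\leq cr'.
\]
This bounds $k$ independently of $\cF$, and proves the claim.

\smallskip\noindent\textbf{Step 4: bounding the cohomology.}
Choose two sections of $H$ without common zeros on $C$, and let $\Gamma$ be
the zero scheme of the first. The sequences
\[
0\to\cF_C(j-1)\to\cF_C(j)\to\cF_C(j)|_\Gamma\to0
\]
and Step~3 give $h^0(\cF_C(j))\leq(j+j_0)\,r\deg_CH$ for $j\geq-j_0$. In
particular, $h^1(\cF_C)=h^0(\cF_C)-\deg\cF$ is bounded.

The same sequences show that $h^1(\cF_C(j))$ is nonincreasing in $j$. Its
values at $j-1$ and $j$ agree exactly when
$H^0(\cF_C(j))\to H^0(\cF_C(j)|_\Gamma)$ is onto. In that case,
multiplication by the second section shows that the restriction is onto for
all larger $j$ too. So $h^1$ is constant from then on, and is zero by Serre
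vanishing. Thus $h^1(\cF_C(j))$ decreases strictly until it vanishes.

Finally, $H^0(\cF_\Sigma(j))=0$ for $j\ll0$, as $\cF_\Sigma$ is torsion-free,
and $H^2(\cF_\Sigma(j))=0$ for $j\gg0$. The sequences
$0\to\cF_\Sigma(j-1)\to\cF_\Sigma(j)\to\cF_C(j)\to0$ now give
\[
\chi_2(\cF)\leq h^0(\cF_\Sigma)+h^2(\cF_\Sigma)\leq
\sum_{j\leq0}h^0(\cF_C(j))+\sum_{j\geq1}h^1(\cF_C(j)).
\]
Both sums are bounded independently of $\cF$.
\end{proof}

\subsection{Completing the proof}

\begin{proposition}[Hodge index theorem]\label{Phodge}
For any nef rational divisor classes $H_1,\dots,H_{e-2}$ on $\bP$, the
quadratic form $a\mapsto\int_\bP D_a^2H_1\cdots H_{e-2}$ on $\mathbb{R}^m$
has at most one positive eigenvalue.
\end{proposition}

\begin{proof}
By continuity and scaling we may assume that the $H_i$ are very ample. Choose
a further very ample $H_{e-1}$, and use the notation of Section~\ref{Sdeg}.
Fix an integer $c>\max(|\deg\cO_X|,\rk\cO_X)$. Let $a\in\ZZ^m$ satisfy
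\begin{equation}\label{Eperp}
\int_\bP D_aH_1\cdots H_{e-1}=0.
\end{equation}
By (D3), all the sheaves $\cO_X(ta)$ have the rank and degree of $\cO_X$. By
Proposition~\ref{Plangton}, each has the class of a $c$-bounded sheaf. So
$\chi_2(\cO_X(ta))$ is bounded above in $t$, by Proposition~\ref{Pbound}. Now
(D3) gives $\int_\bP D_a^2H_1\cdots H_{e-2}\leq0$. Equation~\eqref{Eperp} has
integer coefficients, so by scaling and density the form is negative
semidefinite on its space of real solutions. This space has codimension at
most one.
\end{proof}

We bring in Chern classes by the standard passage to the kernel of a
generating map, which is also used in \cite{NW}.

\begin{proof}[Proof of Theorem~\ref{T3}]
Choose a surjection $\cO_X^{\oplus l}\to\cE$ with kernel $\mathcal{K}$ of
rank $s+1\geq1$. Let $\bP\subseteq X\times\mathbb{P}^{l-1}$ be the bundle of
lines in $\mathcal{K}$, and let $\xi$ be the hyperplane class, which is nef.
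The total Segre class of $\mathcal{K}$ is $c(\mathcal{K})^{-1}=c(\cE)$. Hence
$\pi_*(\xi^{s+j}\cap\pi^*\alpha)=c_j(\cE)\cap\alpha$ for every cycle $\alpha$
on $X$ \cite[Sections~3.1--3.2]{FulI}. Let $\Theta=D_1+\cdots+D_m$, an ample
class on $X$. The polynomial in the theorem is the limit as $t\to0^+$ of
\[
f_t(x)=\int_\bP\Bigl(\sum_ix_i(D_i+t\Theta)\Bigr)^{d-j}(\xi+t\Theta)^{s+j}.
\]

Let $t>0$ be rational. Each coefficient of $f_t$ is a sum of nonnegative
terms, one of which is a positive multiple of
$\int_\bP\Theta^d\xi^s=\int_X\Theta^d>0$. So all monomials of degree $d-j$
occur in $f_t$. Each derivative of order $d-j-2$ is a positive multiple of a
form as in Proposition~\ref{Phodge}, composed with a linear map. Thus $f_t$
is Lorentzian, and so is the limit.
\end{proof}

\section{Lorentzianity of the characters of simple highest weight
modules}\label{Smain}

The Lidskii formula expresses the weight multiplicities of a Verma module as
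mixed volumes; this was used in \cite[Proposition~11]{HMMS} and
\cite[Section~4]{KMS}. We apply it to an alternating sum of Verma characters,
and recognize the result as an intersection number for a simple pair. Fix
$\lambda\in\CC^n$, and fix $q$ and $G$ as in Section~\ref{Slid}.

\subsection{From a simple module to a simple pair}

The \textbf{first step} is to place $V(\lambda)$ in a family. Choose
$\gamma\in\CC^n$ such that $\lambda+\rho-\gamma\in\NN^n$, and such that
$\gamma_i=\gamma_j$ whenever $\lambda_i-\lambda_j\in\ZZ$. Then $W_\gamma$
fixes $\gamma$. Write
\[
\lambda+\rho=\gamma+w\kappa,\qquad\kappa\text{ a partition},\quad
w\in\mathfrak{S}_n.
\]
We break ties in the choice of $w$ so that $(w\rho)_i<(w\rho)_j$ whenever
$i<j$ and $(w\kappa)_i=(w\kappa)_j$. For each partition $z$ put
\[
\ell_z=\gamma+w(\rho+z),\qquad L_z=V[\ell_z].
\]
Theorem~\ref{Ttrans} applies with $\ell=\ell_0$, both to $\ell'=\ell_z$ and
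to $\ell'=\lambda+\rho$. So there are integers $c_u$, indexed by
$u\in W_\gamma w$ and independent of $z$, such that
\begin{equation}\label{Echar}
\ch L_z=\sum_uc_u\ch M[\gamma+u(\rho+z)],\qquad
\ch V(\lambda)=\sum_uc_u\ch M[\gamma+u\kappa].
\end{equation}
Moreover $V(z)\otimes L_0=L_z\oplus L'_z$, where $L_z'$ is the sum of the
components with generalized central character different from that of $L_z$.

The \textbf{second step} is to assemble the $L_z$ into one module.

\begin{lemma}\label{Lsub}
$\bigoplus_zL'_z$ is an $\cR$-submodule of $\cR\otimes L_0$.
\end{lemma}

\begin{proof}
Multiplication $V(z')\otimes L'_z\to V(z+z')\otimes L_0$ is a $\fg$-map. So
it suffices to show that the central character of $L_{z+z'}$ does not occur
in $V(z')\otimes L'_z$.

The module $V(z)\otimes M[\ell_0]$ is filtered by the $M[\ell_0+\tau]$, with
$\tau$ a weight of $V(z)$. Hence $L'_z$ is a quotient of a module filtered by
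such Verma modules with $\tau\neq wz$. So every central character in
$V(z')\otimes L'_z$ is that of some $M[\ell_0+\tau+\tau']$, where
$\tau\neq wz$ and $\tau'$ are weights of $V(z)$ and $V(z')$ respectively. For
the standard inner product,
\[
\langle w\rho,\tau+\tau'\rangle<\langle\rho,z+z'\rangle,\qquad
\|\tau+\tau'\|\leq\|z+z'\|.
\]
The first inequality holds because $\rho$ is strictly dominant. The second
holds because $\tau+\tau'$ lies in the convex hull of the permutations of
$z+z'$. Therefore $\|w\rho+\tau+\tau'\|<\|\rho+z+z'\|$. If we had
$\ell_0+\tau+\tau'=u\ell_{z+z'}$ for a permutation $u$, then
$u\in W_\gamma$, so $u\gamma=\gamma$ and
$w\rho+\tau+\tau'=uw(\rho+z+z')$. This contradicts the strict inequality.
\end{proof}

Let $\cR\rtimes U\fg$ be the smash product, in which $[\xi,y]=\xi\cdot y$ for
$\xi\in\fg$ and $y\in\cR$. It acts on $\cR\otimes L_0$, with $\fg$ acting
diagonally. By Lemma~\ref{Lsub} it also acts on the quotient
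$\bigoplus_zL_z$. Let $\CC[p]$ be the polynomial ring in variables $p_{ik}$
for $i\in[n]$ and $k\in[q]$, and let $\mathcal{D}$ be its Weyl algebra.
Define
\[
\sA=(\cR\rtimes U\fg)\otimes\mathcal{D},\qquad
\sM=\Bigl(\bigoplus_zL_z\Bigr)\otimes\CC[p].
\]
The module $\sM$ is generated by a highest weight vector $v$ of
$L_0\otimes1$. Filter $\sA$ by placing $\cR$ and $\CC[p]$ in $F_0$, and $\fg$
and the $\partial/\partial p_{ik}$ in $F_1$. By the PBW theorem, $\gr\sA$ is
a polynomial ring over $\cR$ in finitely many variables.

We grade $\sA$ by $\ZZ^n\times\ZZ^n$. The generators $y_I$, $E_{ji}$,
$p_{ik}$ and $\partial/\partial p_{ik}$, where the $E_{ji}\in\fg$ are matrix
units, receive the respective degrees
\[
(\omega_{|I|},-\eps_I),\qquad(0,\eps_i-\eps_j),\qquad(0,\eps_i),\qquad
(0,-\eps_i).
\]
Then $\sM$ is a graded module, in which a vector of weight $\mu$ in
$L_z\otimes1$ has degree $(z,\ell_0-\rho-\mu)$. We identify the grading group
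with $\ZZ^{2n}$ via the basis of the $(\omega_k,0)$ and the $(0,\eps_i)$.
Thus $\NN^{2n}$ consists of the pairs $(z,x)$ with $z$ a partition and
$x\in\NN^n$.

\begin{lemma}\label{Lpair}
$(\sA,\sM)$ is a simple pair.
\end{lemma}

\begin{proof}
The symbols of the upper triangular matrices and of the
$\partial/\partial p_{ik}$ vanish in $\gr\sM$. So $\gr\sM$ is generated by
the $y_I$, the $E_{ji}$ with $i<j$, and the $p_{ik}$. Attach $E_{ji}$ to the
edge $i\to j$ of $G$, and $p_{ik}$ to the $k$th edge from $i$ to the sink.
Monomials in these edge variables are then nonnegative integer flows on $G$.

Consider a monomial $y_{I_1}\cdots y_{I_l}\,g$ of degree $(z,x)$, where
$x\in\NN^n$ and $g$ is a monomial in the edge variables. The net outflow of
$g$ is $x+\eps_{I_1}+\cdots+\eps_{I_l}\in\NN^n$. As $G$ is acyclic, $g$ is a
product of paths to the sink, and the number of paths starting at $i$ is the
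net outflow at $i$. Group each $y_{I_t}$ with one path from each vertex of
$I_t$. This factors the monomial into elements of degree
$(\omega_{|I_t|},0)$ and leftover paths of degree $(0,\eps_i)$. There are
finitely many paths, so (S1) follows.

Each $L_z\otimes\CC[p]$ is a simple module over $U\fg\otimes\mathcal{D}$:
by differentiating, one sees that every nonzero submodule meets
$L_z\otimes1$. So if $m,m'\in\sM_{(z,x)}$ and $m\neq0$, some element of
$U\fg\otimes\mathcal{D}$ sends $m$ to $m'$. Its degree zero component does
the same, which proves (S2).
\end{proof}

The \textbf{third step} is to construct a vector bundle on the scheme $X$ of
this pair. For $i,j\in[n]$ we now write
\[
\zeta_j=c_1(\cO_X(\eps_j,0)),\qquad D_i=c_1(\cO_X(0,\eps_i)).
\]
The $D_i$ are $n$ of the $2n$ classes to which Theorem~\ref{T3} applies.

\begin{lemma}\label{Lbundle}
There is a globally generated vector bundle $\cE$ of rank $|\kappa|$ on $X$
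with $c_{|\kappa|}(\cE)=\zeta_1^{\kappa_1}\cdots\zeta_n^{\kappa_n}$.
\end{lemma}

\begin{proof}
A homogeneous element of $\gr\sM$ of any degree $a\in\ZZ^{2n}$ defines a
section of $\cO_X(a)$, compatibly with products. Indeed, on the chart where
an element $f\in S$ of degree $(1,\dots,1)$ is invertible, $y$ is the
fraction $yf^k/f^k$, whose numerator lies in $S$ for large $k$.

Put $\mathcal{V}=\bigoplus_i\cO_X(0,\eps_i)$, which is globally generated.
The sections $y_I$ with $|I|=k$ define a map
\[
\textstyle\bigwedge^k\mathcal{V}=\bigoplus_{|I|=k}\cO_X(0,\eps_I)
\longrightarrow\cO_X(\omega_k,0).
\]
It is surjective, because $S_{(\omega_k,0)}=\sum_Iy_IS_{(0,\eps_I)}$
generates the target. The $y_I$ satisfy the relations of $\cR$. So wherever
our line bundles are trivialized, these maps define a morphism to the flag
variety of Section~\ref{Sflag}. A quotient is determined by its Pl\"ucker
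coordinates, so the local flags glue to a flag of quotient bundles
\[
\mathcal{V}=\cQ_n\twoheadrightarrow\cdots\twoheadrightarrow\cQ_1
\twoheadrightarrow\cQ_0=0,\qquad\det\cQ_k=\cO_X(\omega_k,0).
\]
The kernel of $\cQ_j\to\cQ_{j-1}$ is thus $\cO_X(\eps_j,0)$, and
$c_k(\cQ_k)=\zeta_1\cdots\zeta_k$. Take
$\cE=\bigoplus_k\cQ_k^{\oplus(\kappa_k-\kappa_{k+1})}$, where
$\kappa_{n+1}=0$.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
We first show that for every $\nu\in\CC^n$, the polynomial
\[
Q_{\lambda,\nu}(x):=\sum_{r\in\NN^n}\dim V(\lambda)_{\nu-r}\,\frac{x^r}{r!}
\]
is Lorentzian. By~\eqref{Echar} and the definition of the grading,
\[
\dim\sM_{(z,x)}=\sum_uc_u\,K_G(x+uz+u\rho-w\rho)
\]
for every partition $z$. If all $x_i\geq n$, the arguments of $K_G$ lie in
$\NN^n$. So by Theorem~\ref{Tlid}, the Hilbert polynomial $\chi(\cO_X(z,x))$
has degree at most $d:=|o|$, and its homogeneous part of degree $d$ is
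\[
\Phi(z,x)=\sum_uc_u\operatorname{vol}(x+uz).
\]
By the chain rule,
$\partial_z^\kappa[\operatorname{vol}(x+uz)]
=(\partial^{u\kappa}\operatorname{vol})(x+uz)$. Using~\eqref{Evol}, and then
the second formula in~\eqref{Echar}, we obtain
\begin{equation}\label{Ekey}
\partial_z^\kappa\Phi\big|_{z=0}
=\sum_{r\in\NN^n}\Bigl(\sum_uc_u\,K(r+u\kappa-o)\Bigr)\frac{x^r}{r!}
=Q_{\lambda,\nu_q}(x),\qquad\nu_q:=\gamma+(q-1)\mathbf{1}.
\end{equation}

If $\Phi=0$ or $|\kappa|>d$, this polynomial is zero. Otherwise $\dim X=d$
and
\[
\Phi(z,x)=\frac1{d!}\int_X\Bigl(\sum_jz_j\zeta_j+\sum_ix_iD_i\Bigr)^d.
\]
With $\cE$ as in Lemma~\ref{Lbundle}, equation~\eqref{Ekey} becomes
\[
Q_{\lambda,\nu_q}(x)=\frac1{(d-|\kappa|)!}\int_Xc_{|\kappa|}(\cE)\,
(x_1D_1+\cdots+x_nD_n)^{d-|\kappa|}.
\]
This is Lorentzian by Lemma~\ref{Lpair} and Theorem~\ref{T3}, with the other
$n$ variables set to zero.

Now let $\nu$ be arbitrary. If $\nu\notin\gamma+\ZZ^n$, then
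$Q_{\lambda,\nu}=0$. Otherwise choose $q$ so large that
$\beta=\nu_q-\nu\in\NN^n$. Then
$Q_{\lambda,\nu}=\partial^\beta Q_{\lambda,\nu_q}$ is Lorentzian.

To pass from $Q$ to $P$, put $\mu^*=(-\mu_n,\dots,-\mu_1)$. The automorphism
$E_{ij}\mapsto-E_{n+1-j,\,n+1-i}$ of $\fg$ preserves the Borel subalgebra,
and shows that $\dim V(\lambda)_\mu=\dim V(\lambda^*)_{\mu^*}$. Hence
\[
P_{V(\lambda),\mu}(x_1,\dots,x_n)=Q_{\lambda^*,\mu^*}(x_n,\dots,x_1),
\]
which is Lorentzian by the above, applied to $\lambda^*$.

Assertion~(1) follows from Theorem~\ref{TBH}. For~(2), we may assume that
$i\neq j$ and that the right side of~\eqref{Edisc} is nonzero. Then
$P_{V,\mu-\eps_i-\eps_j}$ is quadratic, and its Hessian has the principal
submatrix
\[
\begin{pmatrix}\dim V_{\mu+\eps_i-\eps_j}&\dim V_\mu\\
\dim V_\mu&\dim V_{\mu-\eps_i+\eps_j}\end{pmatrix}.
\]
This matrix has positive trace and at most one positive eigenvalue, so its
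determinant is nonpositive.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cind}]
Tensoring $L$ with a one-dimensional module over the Levi factor only shifts
$\ch V$. So we may assume that the highest weight $\lambda$ of $L$ satisfies
$\lambda_i-\lambda_j\notin\ZZ$ whenever $i$ and $j$ lie in different blocks.
Any nonzero submodule of $V$ contains a highest weight vector, say of weight
$\mu$. Then $\mu-\lambda\in\ZZ^n$ and $\mu+\rho$ is a permutation of
$\lambda+\rho$, so this permutation preserves each block. Hence $\mu$ and
$\lambda$ have the same block sums. The vector therefore lies in
$1\otimes L$, and generates $V$. Thus $V$ is simple, and Theorem~\ref{T1}
applies.
\end{proof}

\section{Simple weight modules over products of type $A$}\label{Sfinal}

Now let $\fg=\bigoplus_{t=1}^T\mathfrak{gl}_{n_t}(\CC)$, with diagonal
subalgebra $\mathfrak{h}$. We reduce Theorem~\ref{T2} to Theorem~\ref{T1} by
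Mathieu's method of twisted localization \cite{Mat}, applied to one root at a
time. The vectors in a module that are killed by some power of a given root
vector form a submodule. So on a simple module, each root vector acts either
injectively or locally nilpotently. We use two further facts.
\begin{enumerate}
\item[(W1)] Let $V$ be a simple weight module, and suppose there is no root
$\alpha$ for which the root vectors of both $\alpha$ and $-\alpha$ act
injectively. Then $V$ is a highest weight module for some Borel subalgebra
containing $\mathfrak{h}$. This is the case of Fernando's parabolic induction
theorem in which the Levi factor is $\mathfrak{h}$
\cite[Theorem~4.18]{Fer}; see also \cite[Section~1]{Mat}.
\item[(W2)] The powers of a root vector $f$ form an Ore set in $U\fg$. For
each $t\in\CC$, the formula
$\Theta_t(u)=\sum_{i\geq0}\binom ti(\operatorname{ad}f)^i(u)f^{-i}$ defines
an automorphism of $U\fg[f^{-1}]$ \cite[Lemmas~4.2 and~4.3]{Mat}.
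\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{T2}]
It suffices to show that all $P_{V,\mu}$ are Lorentzian, since (1) and (2)
then follow as before. Let $\Psi(V)$ be the set of roots $\beta$ such that
the weights of $V$ contain a ray $\nu+\NN\beta$. We induct on $|\Psi(V)|$.

Suppose first that (W1) applies, as it does when $\Psi(V)$ is empty. After
permuting the coordinates within each block, $V$ is an outer tensor product
of simple highest weight modules over the $\mathfrak{gl}_{n_t}(\CC)$. Then
$P_{V,\mu}$ is a product of polynomials that are Lorentzian by
Theorem~\ref{T1}, so it is Lorentzian.

Otherwise there is a root $\alpha$, with $\mathfrak{sl}_2$-triple $(e,h,f)$,
such that $e$ and $f$ both act injectively. The multiplicities of $V$ are
then constant along $\alpha$-strings. So $\alpha\in\Psi(V)$ and $f$ acts
bijectively. Let $V^t$ be the twist of $V$ by $\Theta_t$, which is a simple
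$U\fg[f^{-1}]$-module. The automorphism $\Theta_t$ fixes $f$ and the Casimir
element $\Omega=4fe+(h+1)^2$, and it sends $y\in\mathfrak{h}$ to
$y+t\alpha(y)$. Thus $V^t_{\nu+t\alpha}=V_\nu$. Fix a weight $\nu_0$ of $V$,
and choose $t$ such that $(\nu_0(h)+2t+1)^2$ is an eigenvalue of $\Omega$ on
$V_{\nu_0}$. Then $fe$, and hence $e$, has a nonzero kernel on $V^t$.

Since $f$ is bijective and commutes with $\Omega$, the eigenvalues of
$\Omega$ on $V^t_{\nu+k\alpha}$ do not depend on $k\in\ZZ$. From
$4fe=\Omega-(h+1)^2$ we conclude that, for each $\nu$,
\begin{equation}\label{Ebij}
e:V^t_{\nu+k\alpha}\to V^t_{\nu+(k+1)\alpha}\text{ is bijective for all but
finitely many }k\in\ZZ.
\end{equation}

Let $U$ be a nonzero $\fg$-submodule of $V^t$. By simplicity over
$U\fg[f^{-1}]$, we have $V^t=\bigcup_kf^{-k}U$. So $U$ contains
$V^t_{\nu-k\alpha}$ for all large $k$. By~\eqref{Ebij}, it does so for all
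$k$ beyond a bound that depends on $\nu$ but not on $U$. Hence the
intersection $V'$ of all nonzero $\fg$-submodules of $V^t$ satisfies
\begin{equation}\label{Elimit}
V'_{\nu-k\alpha}=V^t_{\nu-k\alpha}\qquad\text{for each }\nu\text{ and all }
k\gg0.
\end{equation}
In particular $V'\neq0$, so $V'$ is a simple weight module. It lies in the
nonzero submodule of vectors killed by a power of $e$. By~\eqref{Ebij}, its
weights therefore contain no ray $\nu+\NN\alpha$. They also lie in a
translate of the weights of $V$, so
$\Psi(V')\subseteq\Psi(V)\setminus\{\alpha\}$.

Only finitely many weights enter into~\eqref{Enormal}. So by~\eqref{Elimit},
for each $\mu$ and all large $k$,
\[
P_{V,\mu}=P_{V^t,\,\mu+(t-k)\alpha}=P_{V',\,\mu+(t-k)\alpha}.
\]
The last polynomial is Lorentzian by the induction hypothesis.
\end{proof}

\end{document}
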